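\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\hook}{\mathbin{\lrcorner}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{center}
  \LARGE\bfseries Anti-self-dual Einstein metrics\\
  on resolved surface singularities
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
  We determine which weighted homogeneous surface singularities have a
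  resolution carrying a circle-invariant anti-self-dual
  Poincaré--Einstein metric: they are those whose minimal resolution
  has no \( (-2) \)-curve.  This extends the existence theorem of
  Calderbank and Singer from cyclic quotients to all normal surface
  singularities with a good \( \bC^* \)-action.  Each Sasakian
  structure on the link determines exactly one such metric.  When there
  are \( (-2) \)-curves we obtain orbifold metrics on the canonical
  model.  The metrics are twists of hyperKähler orbifolds, which we
  find by solving a free boundary problem for the complex
  Monge--Ampère equation.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}
\label{sec:introduction}

In dimension four, quaternionic Kähler geometry is the study of
anti-self-dual Einstein metrics.  For negative scalar curvature there
are many local solutions: LeBrun~\cite{LeBrun} showed that any
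real-analytic conformal three-manifold is the infinity of such a metric
on a collar.  Closing up the collar is a global problem.  On the ball
there are the explicit metrics of Pedersen~\cite{Pedersen} and
Hitchin~\cite{Hitchin:iso}, and Biquard~\cite{Biquard} has described
the solutions near the hyperbolic metric.

Calderbank and Singer~\cite{CS} discovered a relation with complex
singularities.  They proved that a resolution of a cyclic quotient
singularity carries complete anti-self-dual Einstein metrics as soon as
its first Chern class is negative.  This is the hypothesis under which
Cheng and Yau~\cite{CY} produce Kähler--Einstein metrics, and it raises
the question whether it is also the right one for anti-self-dual
metrics on other resolutions.  The method of~\cite{CS} needs an action
of a two-torus, which makes the equations linear, and only the cyclic
quotients have one.

With a single circle symmetry, Przanowski~\cite{Przanowski} and
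Tod~\cite{Tod} reduce the equations to the non-linear \( SU(\infty) \)
Toda equation.  Borówka~\cite{Borowka} has described the solutions near
a fixed surface, and Li and Liu~\cite{LiLiu} have solved a Dirichlet
problem for Toda-type equations to obtain Poincaré--Einstein metrics on
disc bundles over Riemann surfaces.  A general resolution also has
isolated fixed points.  There the Toda solution must have singularities
of a precise form, like those prescribed by Gaiotto and
Maldacena~\cite{GM} in another context.  Fillings of Seifert manifolds
with both kinds of fixed set also occur in the physics literature,
where their action is computed on the assumption that they
exist~\cite{BPS}.

The purpose of this paper is to answer the question for every normal
surface singularity with a good \( \bC^* \)-action.  We prove in
Theorem~\ref{thm:exist} that the canonical model of the singularity
always carries circle-invariant anti-self-dual Poincaré--Einstein
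metrics, one for each Sasakian structure on the link.  The canonical
model is smooth exactly when the minimal resolution has \( c_1<0 \).
Theorem~\ref{thm:unique} is the converse: a smooth invariant filling of
the link has to be the minimal resolution, it must have \( c_1<0 \), and
its metric is determined by the transverse complex structure and the
connection at infinity.  We do not treat metrics without the circle
symmetry, or singularities that are not weighted homogeneous.

Our tool is the form of the hyperKähler/quaternionic Kähler
correspondence \cite{Haydys,APP,ACM,Hitchin:hKqK} given by Macia and
Swann~\cite{MS}.  They first deform a hyperKähler metric by an explicit
formula in its rotating symmetry, and then apply the twist construction
of~\cite{Swann}.  Two features of this description matter here.  The
twist is a topological operation, so it may be undone before any
Einstein metric is known.  Also, the formula for the deformation is
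regular at the fixed points of the symmetry and has a double pole on
one level set of the moment map.  That level set becomes the conformal
infinity, and the singularities of the Toda solution become interior
points of a Ricci-flat Kähler orbifold.

\begin{figure}[tp]
  \centering
  \( \begin{array}{ccccc}
       && P &&\\
       & \swarrow && \searrow &\\
       N &&&& M
     \end{array} \)
  \qquad
  \begin{tabular}[c]{ll}
    \( N=P/X \) & canonical model, to be made Einstein\\
    \( P \) & unit circle bundle of \( K_N \)\\
    \( M=P/Y \) & holomorphic symplectic orbifold
  \end{tabular}
  \caption{The double fibration}
  \label{fig:spaces}
\end{figure}

The spaces involved are shown in Figure~\ref{fig:spaces}.  After
recalling the twist in \S\ref{sec:twist}, we use the canonical bundle in
\S\ref{sec:sing} to turn the resolution \( N \) into a holomorphic
symplectic orbifold~\( M \).  We then need a hyperKähler metric on a
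domain of \( M \) whose boundary is a prescribed level of its own moment
map.  This free boundary problem is solved in \S\ref{sec:free}.
Twisting back gives the Einstein metrics in \S\ref{sec:geometry}.  The
converse is proved in \S\ref{sec:unique}, and examples follow in
\S\ref{sec:examples}.

\section{Twists in dimension four}
\label{sec:twist}

Our conventions are \( \omega_I=g(I\cdot,\cdot) \) and \( d^cf=-df\circ
I \).  Circle actions are effective with period~\( 2\pi \).
Anti-self-dual means \( W^+=0 \).  A \emph{Poincaré--Einstein} metric on
a compact manifold or orbifold \( Q \) with boundary is a metric on the
interior with \( \operatorname{Ric}=-3g \), such that \( \rho^2g \)
extends to a smooth metric on \( Q \) for a defining function \( \rho \)
of the boundary.  It is complete, and the conformal class induced on \(
\partial Q \) is its \emph{conformal infinity}.

Let \( (M,g,I,J,K) \) be a hyperKähler four-manifold.  Write \(
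\omega=\omega_I \) and \( \Omega=\omega_J+i\omega_K \).  Suppose that \(
X \) is a Killing field with
\begin{equation}
  \label{eq:rot}
  X\hook\omega=-dz,\qquad L_X\Omega=i\Omega
\end{equation}
for some function~\( z \).  Let \( P\to M \) be a principal circle
bundle with generator \( Y \) and a connection form \( \lambda \)
satisfying \( d\lambda=\omega \).  Lift \( X \) to \( P \), keeping its
name, by requiring \( \lambda(X)=z \).  The twist connection and twist
function are
\begin{equation*}
  \theta=\lambda-X^\flat,\qquad a=-\theta(X)=\norm X^2-z.
\end{equation*}
Here \( X^\flat \) and \( \norm X \) are computed on~\( M \).  Where \(
a\ne0 \), the distribution \( \ker\theta \) is transverse to both \( X
\) and~\( Y \).  It thus carries invariant tensors, and the orientation,
from \( M \) to the \emph{twist} \( Q=P/X \).

\begin{theorem}[{\cite[Theorem~4.1 and Corollary~4.2]{MS}}]
  \label{thm:MS}
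  Over the set \( z<0 \), the twist \( g_Q \) of the metric \( ag/z^2 \)
  is anti-self-dual and Einstein.
\end{theorem}

In the notation of~\cite{MS} the symmetry is \( -X \), and we have taken
\( \mu=z \), \( c=0 \), \( k=1 \) and \( B=-1 \).  Their deformation is
conformal here because the quaternionic span of \( X \) is the whole
tangent space.  The statement is local, so it applies to orbifolds, and
it holds at the zeros of \( X \) by continuity.

\begin{lemma}
  \label{lem:infinity}
  Suppose that \( M \) is a compact orbifold with boundary, that \( z<0
  \) in the interior, and that \( z=0 \) and \( X\ne0 \) on \( \partial M
  \).  If \( Q \) is an orbifold, then \( g_Q \) is Poincaré--Einstein
  with conformal infinity
  \begin{equation*}
    \lambda^2+\norm X^2g_{\mathrm{red}},
  \end{equation*}
  where \( g_{\mathrm{red}} \) is the quotient metric on \( \partial M/X
  \).
\end{lemma}

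\begin{proof}
  The function \( a \) is positive up to the boundary, so \( \bar
  g=z^2g_Q \), the twist of \( ag \), is a smooth metric on~\( Q \).  On
  the boundary \( \abs{dz}_{\bar g}^2=\norm X^2/a=1 \).  Hence the
  sectional curvatures tend to \( -1 \) and the Einstein constant
  is~\( -3 \).

  Now work on the boundary, where \( \lambda(X)=0 \) and so \( \lambda \)
  descends to \( \partial Q \).  The image of \( Y \) in \( Q \) is
  represented in \( \ker\theta \) by \( Y+X/a \), which projects to \(
  X/a \) in~\( M \).  Therefore \( \bar g(Y,Y)=1 \), and on \(
  \ker\theta \) we have \( \bar g(Y,\cdot)=X^\flat=\lambda \).  On the
  vectors tangent to the boundary and orthogonal to \( Y \), the metric
  is \( ag_{\mathrm{red}}=\norm X^2g_{\mathrm{red}} \).
\end{proof}

\section{Weighted homogeneous singularities}
\label{sec:sing}

Let \( Z \) be a normal affine surface with a \emph{good} \( \bC^*
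\)-action, that is, an effective action under which every point tends to
one point \( o \) as \( t\to0 \).  We call \( (Z,o) \) a \emph{weighted
homogeneous singularity}, and write \( Y \) for the generator of the
circle action.  The quotient \( \Sigma=(Z\setminus o)/\bC^* \) is a
compact orbifold Riemann surface, and \( Z\setminus o \) is the
complement of the zero section in an orbifold line bundle of negative
degree over~\( \Sigma \).  Conversely, every such bundle arises in this
way if the complement of its zero section is smooth \cite{OW,Pinkham}.
The link \( L=(Z\setminus o)/\bR_{>0} \) is a Seifert fibration over~\(
\Sigma \).  We omit pull-backs from \( \Sigma \) in the notation.

\begin{definition}
  A \emph{connection} on \( L \) is an invariant one-form \( \vartheta
  \) with \( \vartheta(Y)=1 \).  It is \emph{positive} if \(
  \sigma=d\vartheta \) is a Kähler form on~\( \Sigma \).  We then write
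  \( g_\sigma \) for the corresponding metric on~\( \Sigma \).
\end{definition}

Thus positive connections are the Sasakian structures on \( L \) with
Reeb field \( Y \) and the given transverse complex structure.  Every
Kähler form of the correct total area occurs as~\( \sigma \).

Each exceptional curve \( C \) of the minimal resolution of \( Z \) has
\( K\cdot C\geqslant0 \).  Equality holds exactly for the \( (-2)
\)-curves, the smooth rational curves of self-intersection~\( -2 \).
Contracting these gives the \emph{canonical model} \( N\to Z \).  It is a
complex orbifold with only Du Val singularities, the \( \bC^* \)-action
lifts to it, and \( K_N \) is ample over~\( Z \).  Let \( \overline N \)
be the compactification obtained by attaching \( L \) at infinity.

\begin{theorem}
  \label{thm:exist}
  Let \( N \) be the canonical model of a weighted homogeneous
  singularity, with its complex orientation, and let \( \vartheta \) be
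  a positive connection on the link.  Then \( \overline N \) carries a
  circle-invariant anti-self-dual Poincaré--Einstein metric with
  conformal infinity
  \begin{equation*}
    \vartheta^2+\psi\,g_\sigma
  \end{equation*}
  for some positive function \( \psi\in C^\infty(\Sigma) \).
\end{theorem}

The proof will be completed in \S\ref{sec:geometry}.  We start by
finding the complex surface that is to be twisted.

As \( K_N \) is ample over the affine variety \( Z \), it has a Hermitian
metric of positive curvature.  We make the curvature positive in the
orbifold sense by adding to the potential a small cut-off multiple of
the squared radius in a chart at each singular point.  We then average
over the circle.  Let \( P\subset K_N \) be the unit circle bundle.  Let
\( X \) generate the rotation of its fibres, and lift \( Y \) to \( K_N
\) in the natural way.  The form \( \gamma=-d^c\log\abs{\,\cdot\,} \) on
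\( P \) satisfies \( \gamma(X)=-1 \), and \( d\gamma \) is a Kähler form
on~\( N \).

The function \( m=\gamma(Y) \) on \( N \) has \( dm=-Y\hook d\gamma \),
and at a fixed point it equals the sum of the two weights of~\( Y \).  It
increases outwards along the \( \bR_{>0} \)-orbits, so it attains its
minimum over~\( o \).  At a minimum both weights are non-negative and
they are not both zero.  Hence \( \min m>0 \).  Multiplying the Hermitian
metric by \( \exp(-\sum\abs{f_i}^2) \), for homogeneous generators \( f_i
\) of the coordinate ring of \( Z \), we may also assume that \( m \) is
proper.

\begin{proposition}
  \label{prop:M}
  The orbifold \( M=P/Y \) has a Kähler form \( \omega_*=d\lambda_* \),
  where \( \lambda_*=\gamma/m \), and a holomorphic symplectic
  form~\( \Omega \).  The field \( X \) generates a holomorphic \( \bC^*
  \)-action on \( M \), and \eqref{eq:rot} holds for \( \omega_* \) with
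  moment map \( z_*=-1/m \).
\end{proposition}

\begin{proof}
  Let \( K_N^\times \) be the complement of the zero section.  Along the
  flow of \( -IY \) the function \( \log\abs{\,\cdot\,} \) has derivative
  \( -m\leqslant-\min m \).  So each flow line meets \( P \) exactly once
  and transversely.  This identifies \( M \) with the quotient of \(
  K_N^\times \) by the \( \bC^* \)-action of~\( Y \).  It is therefore a
  complex orbifold, on which scalar multiplication in the fibres acts
  holomorphically.

  The complex tangent space \( \ker\gamma \) of \( P \) maps
  isomorphically and complex linearly to both \( TN \) and \( TM \).  On
  it \( d\lambda_*=d\gamma/m \) is positive of type \( (1,1) \), and \(
  Y\hook d\lambda_*=0 \).  Thus \( \omega_* \) is Kähler, with moment map
  \( \lambda_*(X)=-1/m \).

  The exterior derivative of the tautological two-form is a holomorphic
  volume form on \( K_N^\times \).  It is invariant under \( Y \) and has
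  weight one under~\( X \).  Its contraction with \( Y \) descends to the
  required form~\( \Omega \).
\end{proof}

The passage from \( d\gamma \) to \( \omega_* \) is a change of Reeb
field, called a CR twist by Apostolov and Calderbank~\cite{AC}.

The part of \( P \) over \( o \) projects to a compact subset of \( M \),
which we call the \emph{core}.  It contains the zeros of~\( X \).  Its
complement \( M^+ \) is a Seifert \( \bC^* \)-bundle over~\( \Sigma \).
Put
\begin{equation*}
  E=-IX,\qquad \vol=\tfrac12\Omega\wedge\overline\Omega ,
\end{equation*}
so that \( L_E\vol=2\vol \).  There is a unique invariant function \( s
\) on \( M^+ \) with \( Es=1 \) and
\begin{equation}
  \label{eq:vol}
  \vol=2e^{2s}\,ds\wedge d^cs\wedge\sigma .
\end{equation}
Then \( R=dd^cs \) is a two-form on \( \Sigma \), and invariant functions
on \( M^+ \) are functions of \( (y,s)\in\Sigma\times\bR \).

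\begin{lemma}
  \label{lem:potential}
  There is an invariant function \( F_* \) on \( M^+ \) with \(
  \omega_*=\sigma+dd^cF_* \) and \( EF_*=z_* \).
\end{lemma}

\begin{proof}
  Choose any invariant \( F \) with \( EF=z_* \).  Since \( X\hook
  dd^cF=-d(EF) \), the closed \( (1,1) \)-form \( \sigma'=\omega_*-dd^cF
  \) is annihilated by \( X \) and \( E \), so it comes from~\( \Sigma
  \).  The form \( \lambda_*-d^cF \) vanishes on \( X \) and is \( 1 \)
  on~\( Y \).  It descends to a connection on \( Z\setminus o \) with
  curvature~\( \sigma' \).  Hence \( \sigma' \) and \( \sigma \) have the
  same integral, and we may correct \( F \) by a function on~\( \Sigma
  \).
\end{proof}

\section{The free boundary problem}
\label{sec:free}

To apply Lemma~\ref{lem:infinity} we need a hyperKähler metric on a
domain of \( M \) whose moment map vanishes on the boundary.  The domain
is one of the unknowns.

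\begin{definition}
  An invariant \( C^1 \) function \( F \) on \( M^+ \) is
  \emph{admissible} if there is an \( s_F\in C^\infty(\Sigma) \) such
  that
  \begin{enumerate}
  \item[(i)] \( F=0 \) for \( s\geqslant s_F \),
  \item[(ii)] \( F-F_* \) extends to a smooth function on the compact
    domain \( D_F=M\setminus\{s>s_F\} \), and
  \item[(iii)] \( \omega_F=\omega_*+dd^c(F-F_*) \) is Kähler on \( D_F
    \), including its boundary.
  \end{enumerate}
\end{definition}

The moment map of \( \omega_F \) is \( z=z_*+E(F-F_*) \).  On \( M^+ \)
we have \( z=F_s \), and on \( M^+\cap D_F \) we have \( F_{ss}=\norm
X^2>0 \).  So \( z=0 \) on \( \partial D_F \), whilst \( z<0 \) and \( F>0
\) for \( s<s_F \).  At the zeros of \( X \) we have \( z=z_* \).  The
maximum of \( z \) on the core is attained at such a point, so it is
negative and independent of~\( F \).  Fix a number \( z_1<0 \) greater
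than this maximum.

\begin{theorem}
  \label{thm:MA}
  There is a unique admissible function \( F \) with \(
  \omega_F^2=\vol \) on~\( D_F \).
\end{theorem}

We will use the continuity method.  Near the boundary we work with a
partial Legendre transform, as Kinderlehrer and Nirenberg~\cite{KN} do
for the obstacle problem.  Near the core we keep the complex
coordinates.

\subsection{The Legendre transform}

Let \( F \) be admissible.  As \( E \) is the gradient of \( z \), the
limit of \( F_s \) as \( s\to-\infty \) is a critical value of \( z \),
and so is less than~\( z_1 \).  Thus
\begin{equation}
  \label{eq:Leg}
  \Phi(y,z)=\inf_s\bigl(F(y,s)-zs\bigr)
\end{equation}
is a smooth function on the fixed collar \( \Sigma\times[z_1,0] \).  At
corresponding points \( z=F_s \) and \( s=-\Phi_z \).  We have
\begin{equation}
  \label{eq:Phi}
  \Phi(\cdot,0)=0,\qquad W:=-\Phi_{zz}=\norm X^{-2}>0 .
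\end{equation}
The derivatives of \( F \) and \( \Phi \) along \( \Sigma \) agree, so \(
d^cF=d^c_\Sigma\Phi+z\,d^cs \).  This gives
\begin{equation}
  \label{eq:omega}
  \omega_F=\sigma_z+dz\wedge(d^cs+d^c_\Sigma\Phi_z),\qquad
  \sigma_z:=\sigma+zR+d_\Sigma d^c_\Sigma\Phi .
\end{equation}
In particular \( \sigma_z>0 \) is the reduced Kähler form at level \( z
\), and \( \sigma_0=\sigma \).  Conversely, if \( \Phi \) satisfies
\eqref{eq:Phi} and \( \sigma_z>0 \), then its inverse transform \(
\sup_z(\Phi+zs) \) has the properties required of an admissible function
on the outer part of~\( M^+ \).

Let \( f \) be a smooth invariant function on~\( M \).  By \eqref{eq:vol}
and \eqref{eq:omega}, the equation \( \omega_F^2=e^f\vol \) reads
\begin{equation}
  \label{eq:collar}
  d_\Sigma d^c_\Sigma\Phi+e^{f(y,-\Phi_z)-2\Phi_z}\,\Phi_{zz}\,\sigma
  =-\sigma-zR
\end{equation}
on the collar.  This is quasi-linear and elliptic.

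\begin{lemma}
  \label{lem:start}
  There is an admissible function \( F_0 \).
\end{lemma}

\begin{proof}
  Since \( m \) is proper, \( F_* \) has a Legendre transform \( \Phi_*
  \) on \( \Sigma\times[z_1,0) \).  The integral of \( \sigma+zR \) is
  positive for \( z_1\leqslant z\leqslant0 \).  So there is a smooth \(
  \Psi \) on the closed collar with \( \Psi(\cdot,0)=0 \) and \(
  \sigma+zR+d_\Sigma d^c_\Sigma\Psi>0 \).

  Take \( z_1<z_2<z_3<0 \), and a cut-off function \( \chi(z) \) that is
  \( 1 \) for \( z\leqslant z_3 \) and \( 0 \) near \( z=0 \).  Take a
  smooth convex \( k(z) \) that vanishes for \( z\leqslant z_2 \) and has
  \( k'' \) large on \( [z_3,0] \).  Then
  \begin{equation*}
    \Phi_0=\chi\Phi_*+(1-\chi)\Psi-k(z)+k(0)
  \end{equation*}
  satisfies \eqref{eq:Phi} and has \( \sigma_z>0 \).  Its inverse
  transform equals \( F_*+k(0) \) for \( z\leqslant z_2 \), and we extend
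  it inwards by this formula.
\end{proof}

Choose a smooth invariant function \( f \) of compact support on \( M \)
such that \( \omega_{F_0}^2=e^f\vol \) on~\( D_{F_0} \).  For \(
t\in[0,1] \) we consider
\begin{equation}
  \label{eq:path}
  \omega_F^2=e^{tf}\vol\quad\text{on \( D_F \)},\qquad
  \text{\( F \) admissible}.
\end{equation}
There is a solution at \( t=1 \), and we need one at \( t=0 \).

\subsection{Barriers}

\begin{lemma}
  \label{lem:compare}
  If \( F \) and \( G \) are admissible and \( \omega_F^2>\omega_G^2 \)
  on \( D_F\cap D_G \), then \( F\leqslant G \).
\end{lemma}

\begin{proof}
  The difference \( F-G \) extends to a \( C^1 \) function of compact
  support on~\( M \).  Suppose it has a positive maximum at~\( p \).
  Outside the interior of \( D_F \) we have \( F=0\leqslant G \), so \( p
  \) lies in that interior and the moment map of \( F \) is negative
  at~\( p \).  Since \( E(F-G)=0 \) at \( p \), the same is true for \( G
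  \).  Hence \( p \) is also interior to~\( D_G \).  Then \(
  0<\omega_F\leqslant\omega_G \) at \( p \), which contradicts the
  hypothesis.
\end{proof}

For \( \tau\in\bR \) put \( F^\tau(y,s)=F(y,s+\tau) \).  This is the
pull-back of \( F \) by the flow of~\( E \).  The difference \( F^\tau-F
\) is the integral of the moment map along the flow, so it is smooth
across the core, and \( F^\tau \) is admissible whenever \( F \) is.  Its
Legendre transform is \( \Phi+\tau z \).  Because \( X \) rotates \(
\Omega \), the flow multiplies \( \vol \) by \( e^{2\tau} \), and this
supplies barriers on both sides.

\begin{corollary}
  \label{cor:barrier}
  Let \( \Lambda>\max\abs f \).  Every solution of \eqref{eq:path}
  satisfies
  \begin{equation*}
    F_0^{\Lambda}\leqslant F\leqslant F_0^{-\Lambda},\qquad
    D_F\subset D_{F_0^{-\Lambda}},\qquad
    \abs{\Phi-\Phi_0}\leqslant\Lambda\abs z .
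  \end{equation*}
  For \( t=0 \) there is at most one solution.
\end{corollary}

\begin{proof}
  The first inequalities follow from Lemma~\ref{lem:compare}.  They imply
  the second statement because \( F>0 \) for \( s<s_F \), and the third
  because \eqref{eq:Leg} preserves order.  If \( F \) and \( G \) are
  solutions for \( t=0 \), then \( F^\tau\leqslant G\leqslant F^{-\tau}
  \) for all \( \tau>0 \), so \( F=G \).
\end{proof}

\subsection{Closedness}

\begin{lemma}
  \label{lem:collar}
  For each \( z_2\in(z_1,0) \), all derivatives of the Legendre
  transforms of solutions of \eqref{eq:path} are uniformly bounded on \(
  \Sigma\times[z_2,0] \).
\end{lemma}

\begin{proof}
  We shrink the collar slightly at each step.
  Corollary~\ref{cor:barrier} bounds \( \Phi \), and it bounds \( \Phi_z
  \) along \( z=0 \).  By concavity,
  \begin{equation*}
    \Phi_z(y,0)\leqslant\Phi_z(y,z)\leqslant
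    \frac{\Phi(y,z)-\Phi(y,z_1)}{z-z_1},
  \end{equation*}
  so \( \Phi_z \) is bounded.

  In conformal coordinates \( (y_1,y_2) \) on an orbifold chart of \(
  \Sigma \), equation~\eqref{eq:collar} for \( tf \) has the form
  \begin{equation}
    \label{eq:div}
    \Delta_y\Phi+\partial_z\bigl(A(y,\Phi_z)\bigr)=B(y,z).
  \end{equation}
  The functions \( A(y,p) \) and \( B \) are smooth, uniformly in \( t
  \), with \( A_p>0 \) and \( B \) affine in~\( z \).  The coefficient \(
  b=A_p(y,\Phi_z) \) lies between two positive constants.  Multiply
  \eqref{eq:div} by \( \chi^2\Phi \), for a cut-off function \( \chi \)
  that need not vanish on \( z=0 \), and integrate.  This bounds \(
  \nabla\Phi \) locally in~\( L^2 \).

  Each \( v=\Phi_{y_i} \) vanishes on \( z=0 \) and satisfies the
  uniformly elliptic equation
  \begin{equation*}
    \Delta_yv+\partial_z(bv_z+A_{y_i})=B_{y_i},
  \end{equation*}
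  in which \( A_{y_i} \) and \( B_{y_i} \) are bounded.  The local
  maximum estimates for equations in divergence form \cite[Theorems~8.17
  and~8.25]{GT} bound \( v \) up to \( z=0 \).  The whole gradient of \(
  \Phi \) is now bounded.  The interior and boundary Hölder estimates for
  the gradient \cite[\S13.1]{GT} then bound \( \Phi \) in \( C^{1,\alpha}
  \), and the Schauder estimates give the rest.
\end{proof}

\begin{proposition}
  \label{prop:closed}
  The set of \( t \) for which \eqref{eq:path} has a solution is closed.
\end{proposition}

\begin{proof}
  Let \( F_n \) be solutions for \( t_n\to t \).  By
  Lemma~\ref{lem:collar} we may assume that \( \Phi_n\to\Phi \) smoothly
  on compact subsets of \( \Sigma\times(z_1,0] \).  The limit has \(
  W=-\Phi_{zz}\geqslant0 \).  Differentiating \eqref{eq:div} twice in \( z
  \) gives
  \begin{equation*}
    \Delta_yW+\partial_z^2(bW)=0 .
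  \end{equation*}
  On \( z=0 \), equation~\eqref{eq:collar} says that \(
  e^{tf-2\Phi_z}W=1 \).  The strong maximum principle therefore gives \(
  W>0 \) everywhere, and then \( \sigma_z>0 \) by~\eqref{eq:collar}.

  Fix \( z_2\in(z_1,0) \) and let \( D'\subset M \) be the compact domain
  bounded by the hypersurface \( s=-\Phi_z(y,z_2) \).  We have shown that
  \( D'\subset D_{F_n} \) for large \( n \), and that near \( \partial D'
  \) the \( F_n \) converge smoothly to the potential of a Kähler form.

  Let \( \omega' \) be the Kähler form of \( F_0^{-\Lambda} \) and put \(
  \varphi_n=F_n-F_0^{-\Lambda} \).  By Corollary~\ref{cor:barrier}, the
  form \( \omega' \) is Kähler on \( D' \) and the \( \varphi_n \) are
  uniformly bounded.  The volume forms of \(
  \omega_n=\omega'+dd^c\varphi_n \) converge smoothly.  So the Aubin--Yau
  inequality \cite{Yau}, \cite[Chapter~3]{Sz} holds with uniform
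  constants:
  \begin{equation*}
    \Delta_{\omega_n}\bigl(\log\tr_{\omega'}\omega_n-C_1\varphi_n\bigr)
    \geqslant\tr_{\omega_n}\omega'-C_2 .
  \end{equation*}
  The function in brackets is bounded on \( \partial D' \).  At an
  interior maximum \( \tr_{\omega_n}\omega' \) is bounded, and hence so
  is \( \tr_{\omega'}\omega_n \).  Thus the \( \omega_n \) are uniformly
  equivalent to \( \omega' \) on~\( D' \).

  The interior Evans--Krylov and Schauder estimates, applied in orbifold
  charts, give a subsequence that converges smoothly on~\( D' \).
  Together with \( \Phi \), its limit defines a solution
  of~\eqref{eq:path}.
\end{proof}

\subsection{Openness}

The Legendre transform is not a differentiable map of a Hölder space to
itself.  We therefore solve on two overlapping regions, and compare the
two solutions only where they are smooth.

\begin{proposition}
  \label{prop:open}
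  The set of \( t \) for which \eqref{eq:path} has a solution is open.
\end{proposition}

\begin{proof}
  Let \( F \) be a solution at \( t_0 \), with transform~\( \Phi \).
  Choose \( z_1<z_2<z_3<0 \) and put \( D'=\{z\leqslant z_3\}\subset D_F
  \).  We identify invariant functions on \( \partial D' \) with
  functions on~\( \Sigma \).  For \( t \) near \( t_0 \) and small \(
  p,q\in C^{2,\alpha}(\Sigma) \), consider two Dirichlet problems.
  \begin{enumerate}
  \item[(i)] Find an invariant \( F^-=F+\varphi \) on \( D' \) with \(
    (\omega_F+dd^c\varphi)^2=e^{tf}\vol \) and \( \varphi=p \) on \(
    \partial D' \).
  \item[(ii)] Find \( \Phi^+ \) on \( \Sigma\times[z_2,0] \) solving
    \eqref{eq:collar} for \( tf \), with \( \Phi^+=\Phi+q \) at \( z=z_2
    \) and \( \Phi^+=0 \) at \( z=0 \).
  \end{enumerate}
  Both linearisations are elliptic with no term of order zero.  So the
  implicit function theorem gives solutions near \( F \) and \( \Phi \)
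  in \( C^{2,\alpha} \).  By interior regularity, they depend smoothly on
  \( (t,p,q) \) in every \( C^k \)-norm on compact subsets of the
  interior.

  Let \( \Phi^- \) be the transform of \( F^- \), and let \( F^+ \) be the
  inverse transform of \( \Phi^+ \).  Define
  \begin{equation*}
    T_t(p,q)=\bigl((F^+-F)|_{\partial D'},\;(\Phi^--\Phi)|_{z=z_2}\bigr).
  \end{equation*}
  This uses only interior values of the two solutions.  Hence \( T \) is
  \( C^1 \), and its derivative in \( (p,q) \) is compact.  The
  derivative of the Legendre transform is given by \( \delta\Phi=\delta F
  \) at corresponding points.  So at \( (t_0,0,0) \),
  \begin{equation*}
    DT(p,q)=(v_q|_{z=z_3},\,u_p|_{z=z_2}),
  \end{equation*}
  where \( u_p \) and \( v_q \) solve the linearisations of (i) and~(ii).
  The maximum principle gives \( \sup\abs{u_p}\leqslant\sup\abs p \).  As
  \( v_q \) vanishes at \( z=0 \), it also gives \(
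  \sup_{z=z_3}\abs{v_q}<\sup\abs q \) unless \( q=0 \).  Thus \( 1-DT \)
  is injective, and so invertible.  It follows that \( T_t \) has a small
  fixed point for each \( t \) near~\( t_0 \).

  For this fixed point \( F^+=F^- \) on \( \partial D' \) and \(
  \Phi^+=\Phi^- \) at \( z=z_2 \).  We must show that the two solutions
  agree in between.  Both \( F^+ \) and \( F^- \) have the function \(
  \ell=\Phi^\pm(y,z_2)+z_2s \) as their tangent line in \( s \) of
  slope~\( z_2 \).  Replace each by \( \ell \) to the left of its point of
  tangency, and let \( \delta \) be the difference of the resulting
  functions on \( D'\cap M^+ \).  Then \( \delta \) vanishes on \(
  \partial D' \) and for \( s\ll0 \).

  Suppose that \( \delta \) has a non-zero maximum or minimum.  At such a
  point the two slopes agree.  Their common value exceeds \( z_2 \), for
  otherwise both functions would equal \( \ell \) there.  So near the
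  point \( \delta=F^+-F^- \) and \( (\omega_{F^+}+\omega_{F^-})\wedge
  dd^c\delta=0 \).  By the strong maximum principle, the set where the
  extremum is attained is open as well as closed, which is impossible.
  Thus \( \delta=0 \), and \( F^- \) and \( F^+ \) fit together.  The
  result is smooth up to \( z=0 \) by the Schauder theory for~(ii), so it
  solves~\eqref{eq:path}.
\end{proof}

Theorem~\ref{thm:MA} now follows from Lemma~\ref{lem:start},
Corollary~\ref{cor:barrier} and Propositions~\ref{prop:closed}
and~\ref{prop:open}.

\section{The Einstein metrics}
\label{sec:geometry}

We may now twist back.

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
  Let \( F \) be given by Theorem~\ref{thm:MA}, with \(
  \sigma=d\vartheta \).  The equation \(
  \omega_F^2=\frac12\Omega\wedge\overline\Omega \) says that \(
  (\omega_F,\Omega) \) is a hyperKähler structure on \( D_F \), and \( X
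  \) satisfies~\eqref{eq:rot}.  On the part of \( P \) over \( D_F \) put
  \begin{equation*}
    \lambda=\lambda_*+d^c(F-F_*).
  \end{equation*}
  Then \( \lambda(Y)=1 \), \( d\lambda=\omega_F \) and \( \lambda(X)=z
  \).  So the lift of \( X \) required in \S\ref{sec:twist} is the
  original rotation of the fibres of \( P\to N \).  The twist \( Q \) is
  therefore a domain in~\( N \), and has no singular points other than
  those of~\( N \).

  Moving along the \( s \)-lines gives an equivariant isotopy from \( D_F
  \) to \( \{z_*\leqslant z_1\} \), which we lift equivariantly to~\( P
  \).  Thus \( Q \) is equivariantly diffeomorphic to \(
  \{m\leqslant-1/z_1\} \), and so to \( \overline N \), by a map that
  induces the identity on~\( \Sigma \).

  Over the interior, both \( \gamma \) and \( \theta \) are positive on \(
  Y \) and negative on \( X \), and so are their convex combinations.
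  Hence \( \ker\theta \) induces the same orientation on \( Q \) as \(
  \ker\gamma \), namely the complex one.

  By Theorem~\ref{thm:MS} and Lemma~\ref{lem:infinity}, the metric \( g_Q
  \) is anti-self-dual and Poincaré--Einstein, and it is invariant
  under~\( Y \).  Its conformal infinity is \( \lambda^2+\psi g_\sigma \)
  with \( \psi=\norm X^2 \).  By \eqref{eq:omega}, the form \( \lambda \)
  restricts to a connection on \( L \) with curvature~\( \sigma \).

  It remains to make this connection equal to \( \vartheta \).  The
  difference \( \beta=\vartheta-\lambda \) is a closed invariant one-form
  on~\( L \).  The intersection form of \( N \) is non-degenerate, so \(
  H^1(\overline N,\bR)\to H^1(L,\bR) \) is onto, and \( \beta \) extends
  to a closed invariant form on~\( Q \).  The function \( \beta(Y) \) is
  constant, and so zero.  Thus \( \lambda+\beta \) satisfies the same
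  three conditions as \( \lambda \), and we twist with it instead.
\end{proof}

\section{Uniqueness}
\label{sec:unique}

Throughout this section \( (Q,g) \) is a smooth connected anti-self-dual
Poincaré--Einstein manifold with connected boundary~\( L \).  We assume
that a circle acts on \( Q \), isometrically and with no fixed points
on~\( L \).  Let \( Y \) be its generator.  The conformal infinity has a
unique representative of the form \( \vartheta^2+h \), with \( \vartheta
\) a connection and \( h \) a metric on \( \Sigma=L/S^1 \).  We say that
the Euler number of \( L \) is negative if \( \int_L\vartheta\wedge
d\vartheta>0 \) for the boundary orientation.  This holds for the link of
any weighted homogeneous singularity.

\begin{theorem}
  \label{thm:unique}
  Suppose that the Euler number of \( L \) is negative.
  \begin{enumerate}
  \item[(i)] The manifold \( Q \) is equivariantly diffeomorphic to the
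    compactified minimal resolution of a weighted homogeneous singularity
    with link~\( L \), and this resolution has no \( (-2) \)-curve.
  \item[(ii)] Up to equivariant isometry, \( (Q,g) \) is determined by \(
    \vartheta \) and the conformal class of~\( h \).
  \end{enumerate}
\end{theorem}

The configuration of curves in the minimal resolution depends only on
the Seifert invariants of the link~\cite{OW}.  Combining the two
theorems, we obtain:

\begin{corollary}
  \label{cor:iff}
  The link of a weighted homogeneous singularity bounds a smooth
  anti-self-dual Poincaré--Einstein manifold, to which its circle action
  extends isometrically, if and only if the minimal resolution has no \(
  (-2) \)-curve.  In that case, for each positive connection \(
  \vartheta \) there is exactly one such manifold with conformal infinity
  of the form \( \vartheta^2+\psi g_\sigma \).
\end{corollary}

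For the proof we recall the local theory \cite{Przanowski,Tod}.  The
self-dual form \( \mu=(dY^\flat)^+ \) satisfies
\begin{equation}
  \label{eq:twistor}
  \nabla_U\mu=2(U^\flat\wedge Y^\flat)^+ .
\end{equation}
Where it is non-zero, write \( \mu=m\,\omega_I \) with \( m>0 \), and put
\( z=-1/m \).  Then \( I \) is integrable, and \( z^2g \) is Kähler with
moment map~\( z \).  At a fixed point, \( m \) is the sum of the weights.
Where also \( Y\ne0 \), we have
\begin{equation}
  \label{eq:Tod}
  \begin{gathered}
    z^2g=V\bigl(dz^2+e^u(dy_1^2+dy_2^2)\bigr)+V^{-1}\vartheta^2,\\
    V=1-\tfrac12zu_z,\qquad \Delta_yu+(e^u)_{zz}=0 .
  \end{gathered}
\end{equation}
Here \( y_1+iy_2 \) is an invariant holomorphic coordinate, \(
\vartheta(Y)=1 \), and \( d\vartheta \) is determined by~\( u \).  On a
level set of \( z \) one has \( d\vartheta=(Ve^u)_z\,dy_1\wedge dy_2 \).

Write \( g=\rho^{-2}\bar g \) near the boundary.  Then \( \rho^3dY^\flat
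\) is smooth, with the non-zero decomposable boundary value \(
-2\,d\rho\wedge\bar g(Y,\cdot) \).  So \( I \) extends smoothly, \( -z \)
is a defining function, and \eqref{eq:Tod} holds up to \( z=0 \).  In
particular \( m\to\infty \) at the boundary.

\subsection{The topology of the filling}

We first show that \( \mu \) has no zeros.  By \eqref{eq:twistor}, \(
\nabla\mu \) has rank three where \( Y\ne0 \).  If \( Y \) and \( \mu \)
vanish together, then \( \nabla Y \) is anti-self-dual and non-zero, so
the zero of \( Y \) is isolated.  Thus the zero set of \( \mu \) has
dimension at most one, and its complement \( Q^\circ \) in the interior
is connected.

The function \( m\colon Q^\circ\to(0,\infty) \) is proper.  Since \( -1/m
\) is a moment map, it is a Morse--Bott function with even indices, and
it has finitely many critical components.  The components of \(
\{m\leqslant c\} \) therefore never merge as \( c \) increases.  As \(
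Q^\circ \) is connected, each of these sets is connected, and any local
minimum of \( m \) is a global minimum.

Off the fixed set, the form \( \vartheta=Y^\flat/g(Y,Y) \) has \(
d\vartheta\wedge d\vartheta=0 \).  Stokes' theorem gives the localisation
formula
\begin{equation*}
  \frac1{4\pi^2}\int_L\vartheta\wedge d\vartheta
  =\sum_p\frac1{w_1(p)w_2(p)}-\sum_SS\cdot S ,
\end{equation*}
where \( p \) runs over the isolated fixed points, with oriented weights
\( w_1,w_2 \), and \( S \) runs over the fixed surfaces.  The left side
is positive.  So there is either a fixed surface or a fixed point with \(
w_1w_2>0 \).  At such a point \( \mu\ne0 \) and the weights with respect
to \( I \) are non-negative, so it is a local minimum of~\( m \).  Hence
\( m \) is bounded away from zero on \( Q^\circ \), and \( \mu \) has no
zeros.

Now \( (Q,I) \) is a complex surface, and the gradient \( -IY \) of \( m
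\) points outwards along~\( L \).  The CR structure \( (\ker\vartheta,I)
\) makes \( L \) the unit circle bundle of a holomorphic orbifold line
bundle of negative degree over~\( \Sigma \).  Let \( (Z,o) \) be the
corresponding singularity.  The inward flow embeds the punctured unit
disc bundle holomorphically in~\( Q \).  Extend the inverse of this
embedding by sending the rest of \( Q \) to~\( o \).  The resulting map
is continuous, and so holomorphic by Radó's theorem.  It exhibits \( Q \)
as a resolution of a compact invariant neighbourhood of~\( o \).

Let \( C \) be an irreducible exceptional curve.  If \( C \) is not
fixed, its normalisation is a sphere rotated with some speed \( n>0 \).
Then \( n\,K\cdot C \) is the increase in the sum of the weights from the
bottom of \( C \) to the top.  This is the increase in \( m \), which is
positive.  If \( C \) is fixed, then \( I \) is parallel along \( C \)
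by~\eqref{eq:twistor}.  So \( K|_C \) is a parallel subbundle of \(
\Lambda^+ \).  The curvature of \( \Lambda^+ \) is pointwise that of
hyperbolic space, and this gives \( 2\pi K\cdot
C=\operatorname{Area}(C)>0 \).  Thus there are no \( (-1) \)-curves or \(
(-2) \)-curves, which proves part~(i) of Theorem~\ref{thm:unique}.

\subsection{The metric}

Let \( g \) and \( g' \) be two fillings with the same \( \vartheta \)
and the same conformal structure on~\( \Sigma \).  The construction above
identifies both with the same domain in the same minimal resolution.
Their moment maps agree at the fixed points, since these values are given
by the weights.  Let \( z_0 \) be the common minimum.

For a regular value \( z\in(z_0,0] \), the two level sets meet the same
complex orbits.  So the two reduced spaces are the same complex orbifold.
All but finitely many non-constant complex orbits run from the minimum to
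the boundary, and these are parametrised by a cofinite set \(
\Sigma^\circ\subset\Sigma \).  Let \( \nu(z)=e^u\,dy_1\wedge dy_2 \) and
\( \nu'(z)=e^{u'}\,dy_1\wedge dy_2 \) be the area forms given by
\eqref{eq:Tod}, and put
\begin{equation*}
  \delta(z)=\int_{\Sigma^\circ}\abs{\nu(z)-\nu'(z)} .
\end{equation*}

We claim that \( \delta \) is convex.  The functions \( e^u-e^{u'} \) and
\( u-u' \) have the same sign, so Kato's inequality gives
\begin{equation*}
  \partial_z^2\abs{e^u-e^{u'}}+\Delta_y\abs{u-u'}\geqslant0
\end{equation*}
as distributions.  Integrating over the closed reduced orbifold shows
that \( \delta \) is convex between critical values.

To cross a critical value, note that \( V\nu \) is the reduced Kähler
form.  It is positive and pointwise continuous in \( z \) on \(
\Sigma^\circ \), and its integral is continuous by the
Duistermaat--Heckman theorem.  By Scheffé's lemma it is continuous as a
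curve in~\( L^1 \).  So is \( \nu \), because \( V^{-1}=z^2g(Y,Y) \) is
bounded.  From \( \partial_z\nu=2(\nu-V\nu)/z \) we see that \( \nu \) is
a \( C^1 \) curve in \( L^1 \), and the same holds for~\( \nu' \).  For
the norm of a \( C^1 \) curve, the left derivative is at most the right
derivative.  This proves the claim.

At \( z=0 \), equation~\eqref{eq:Tod} gives \(
\partial_z\nu=2\,d\vartheta=\partial_z\nu' \).  So the derivative of \(
\delta \) vanishes there, and \( \delta \) is non-increasing.  As \( z\to
z_0 \), the function \( V^{-1} \) tends uniformly to zero whilst \( \int
V\nu \) stays bounded, and likewise for~\( g' \).  Hence \( \delta\to0
\), and we conclude that \( \delta\equiv0 \).

Thus \( u=u' \).  The two connection forms in \eqref{eq:Tod} then have
the same curvature, and they agree on~\( L \).  Transport along the
gradient lines gives an equivariant isometry between the parts over \(
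\Sigma^\circ\times(z_0,0) \).  Their complements have codimension at
least two, so the isometry extends.  This completes the proof of
Theorem~\ref{thm:unique}.

\section{Examples}
\label{sec:examples}

\begin{enumerate}
\item[(i)] Let \( N \) be the total space of \( \mathcal O(-p) \) over \(
  \bC P^1 \), with \( p\geqslant3 \), and let \( \sigma \) be round.  Then
  \( M=T^*\bC P^1 \), the moment map runs from \( -1 \) to \( 0 \), and \(
  \sigma_z \) has area \( 2\pi(p+2z) \).  The solution in
  Theorem~\ref{thm:MA} is a piece of the Eguchi--Hanson metric whose zero
  section has area \( 2\pi(p-2) \).  Its twist is the known \( U(2)
  \)-invariant metric, cf.~\cite{CS}.
\item[(ii)] Take any negative definite star-shaped configuration of
  curves, with a central curve of arbitrary genus and chains of rational
  curves attached to it.  Suppose that each rational curve has
  self-intersection at most~\( -3 \).  This is the exceptional set of a
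  weighted homogeneous singularity \cite{OW,Pinkham}, so the plumbed
  manifold carries smooth anti-self-dual Poincaré--Einstein metrics.
  The form \( \sigma \) can be read off from the conformal infinity and
  the circle action, so the metrics depend on an arbitrary function of
  two variables.  With three or more chains, the boundary has no
  effective action of a two-torus, and none of these metrics is toric.
\item[(iii)] For coprime \( p,q\geqslant2 \), the minimal resolution of
  \( x_1^p+x_2^q+x_3^{pq+1}=0 \) has a single exceptional curve~\( C \).
  It is rational, with one cusp of type \( (p,q) \), and \( C\cdot C=-1
  \).  Thus \( K\cdot C=(p-1)(q-1)-1>0 \).  So each Brieskorn homology
  sphere \( \Sigma(p,q,pq+1) \) is the conformal boundary of a smooth
  anti-self-dual Einstein manifold that is homotopy equivalent to~\( S^2
  \).
\item[(iv)] The minimal resolution of a non-cyclic quotient singularity
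  always contains a \( (-2) \)-curve, because its link has an exceptional
  fibre of multiplicity two.  By Corollary~\ref{cor:iff} these links have
  no smooth invariant filling, whereas Theorem~\ref{thm:exist} fills each
  of them with an orbifold having only Du Val singularities.
\end{enumerate}

\end{document}
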